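\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Sy{\mathbb S}
\def\e{\varepsilon}\def\dv{\operatorname{div}}
\def\bA{\mathbf A}\def\bB{\mathbf B}\def\bC{\mathbf C}
\def\jx{\langle x\rangle}\def\K{\mathcal K}\def\vs{\varsigma}
\def\cH{\mathcal H}\def\cO{\mathcal O}

\begin{document}
\title{Temporal chaos for a scalar gradient heat equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded solutions of $\partial_tu=\Delta u-u+u^3$ in $\R^N$, with the topology of locally uniform convergence. The equation is formally a gradient flow, and for $N\le2$ every compact invariant set has zero topological entropy. We show that for $N=3$ there is a compact invariant set with a global cross-section whose return map factors onto the full shift. Positive entropy therefore occurs exactly when $N\ge3$. The solutions consist of infinitely many spikes, arranged so as to behave like a prescribed nonlinear elastic body.
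\end{abstract}
\maketitle

\section{Introduction}

The question addressed in this paper is whether a scalar, autonomous and spatially homogeneous equation
\begin{equation}\label{rd}
\partial_tu=\Delta u+g(u),\qquad\text{in }\R^N\times\R,
\end{equation}
can be chaotic in time. We work with the model case
\begin{equation}\label{eq}
\partial_tu=\Delta u-u+u^3 .
\end{equation}
By a \emph{compact invariant set} we mean a uniformly bounded set of functions which is compact in $C_{\rm loc}(\R^N)$ and is a union of entire orbits. Entropy always means the topological entropy of the time evolution on such a set.

In a bounded domain the energy is a strict Lyapunov function, and the entropy is zero. In $\R^N$ the energy of a bounded solution may be infinite, and its $\omega$-limit set may contain non-stationary orbits \cite{ER,Po}. Gallay and Slijep\v cevi\'c \cite{GS1,GS2} proved that for $N\le2$ a bounded solution of \eqref{rd} still spends a fraction $1-o(1)$ of the time interval $[0,T]$ in any neighborhood of the set of equilibria. This forces zero entropy. For $N\ge3$ they gave counterexamples to gradient-like behavior, with a nonlinearity depending on $x$. Zelik \cite{Ze} showed that the entropy \emph{per unit volume} of a formally gradient system vanishes in every dimension; see also \cite{Sl}. That result leaves the entropy itself undetermined. The constructions of chaos in \cite{TZ,ZM} use either a non-gradient equation or a time-dependent forcing.

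Our goal is to settle the question in the lowest dimension left open, and hence in all dimensions. We prove (Theorem \ref{main}) that \eqref{eq} has a compact invariant set of positive entropy in $\R^3$. On this set a pattern in a fixed ball cycles forever, at a rate bounded above and below. Each cycle can be performed in one of two ways, and every bi-infinite sequence of choices occurs. In particular, the $\omega$-limit sets of these solutions contain no equilibrium. The solutions change sign, and we make no claim about nonnegative ones.

The energy dissipated near the origin has to come from infinity. We first design an elastic body which transmits it. The body has a core with five soft modes, surrounded by shells that act like a train of gears, each turning more slowly than the one inside it. We then build this body from spikes of \eqref{eq} and show that the errors remain harmless for all time. The use of chains of equal or alternating spikes as bars, and of small subnetworks at the vertices, is due to Ao, Musso, Pacard and Wei \cite{AMPW} in the stationary case. The synthesis of elastic energies from springs goes back to Camar-Eddine and Seppecher \cite{CS}. Center manifolds for infinitely many pulses were constructed by Zelik and Mielke \cite{ZM}. Our final degree argument is in the spirit of \cite{SW}.

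The paper is organized as follows. Section \ref{s2} fixes the notation and treats the linear elastic medium. Section \ref{s3} constructs the nonlinear one. In Section \ref{s4} we realize it by a network of spikes. Section \ref{s5} contains the a priori estimates, and Section \ref{s6} the main results.

\section{Some results on linear elastic media}\label{s2}

\subsection{Functional framework}
The parameters are chosen in the following order: two large integers $k_1\ll k_2$, then small numbers $\beta$ and $\eta$, then the constants of Section \ref{s3}, then a large $r_0$, and last a large $R_0$. We set
\[
\gamma=(k_2+\tfrac{37}4)\beta,\quad \delta=\tfrac54\beta,\quad \alpha=\tfrac1{10}\beta,\quad a=3-\gamma-2\beta,\quad \vs=r_0^{-a},\quad M=r_0^{\beta/20},
\]
and take $\beta$ so small that $\gamma$ is small. Unless stated otherwise, $C$ and $c$ do not depend on $r_0,R_0$. The symbol $o(1)$ refers to $r_0\to\infty$, with $R_0$ large in terms of $r_0$. The letter $\chi$ denotes various cut-off functions.

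Let $\Sy$ be the space of symmetric $3\times3$ matrices and $\Sy_0$ the traceless ones. We write $\e(v)$ for the symmetric gradient, $\hat x=x/|x|$ and $\jx=(1+|x|^2)^{1/2}$. \emph{All displacements and forces are odd under $x\mapsto-x$, and all stresses and coefficients are even.} We use the norms
\[
\|F\|_\rho=\sup_x\ \jx^\rho\big(|F(x)|+\jx^\alpha[F]_{C^\alpha(B(x,\jx/2))}\big).
\]
An elasticity tensor is a field of symmetric linear maps of $\Sy$. It is \emph{elliptic} if it is positive on symmetrized rank-one matrices. The basic example is $\bC_0\e=2\e-(\operatorname{tr}\e)I$, for which $\dv\bC_0\e(v)=\Delta v$.

We recall the following facts from the theory of conical points \cite{KMR,MP}. Let an elliptic tensor be smooth and homogeneous of degree $-\gamma$ outside a ball. Its \emph{exponents} are the degrees of the homogeneous solutions. They depend continuously on the tensor, counted with multiplicity. If no exponent has real part $1-\rho$, the operator is Fredholm from $\{\|\nabla v\|_\rho<\infty\}$ to $\{\dv F:\|F\|_{\rho+\gamma}<\infty\}$. Under the same condition the homogeneous operator on $\R^3\setminus\{0\}$, with $|x|$ in place of $\jx$, is an isomorphism. Solutions for two weights differ by terms belonging to the intermediate exponents.

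A family of fields depending linearly on $E\in\Sy_0$ is \emph{equivariant} if it commutes with the action of $O(3)$. We need two properties of such families.

\begin{enumerate}
\item[(E1)] An equivariant force supported away from $0$ is the divergence of an equivariant symmetric stress, with the same radial support and with size $|x|$ times larger. Indeed, with $Y=\hat x\cdot E\hat x$ the force has the form $f_1(r)Y\hat x+f_2(r)\nabla_SY$. The tangential stress $r(p_1Yg_S+p_2\mathring\nabla_S^2Y)$, where $g_S$ is the metric of the sphere and $\mathring\nabla^2_S$ its traceless Hessian, has divergence $-2p_1Y\hat x+(p_1-2p_2)\nabla_SY$.
\item[(E2)] If $P_E,P'_E$ are equivariant and $\Sy$-valued, then $P_E(x):P'_F(x)$ is symmetric in $E,F$. This holds because $\Sy_0$ splits into three inequivalent, absolutely irreducible representations of the stabilizer $O(2)$ of $x$.
\end{enumerate}

\subsection{A medium with five soft modes}

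\begin{lemma}\label{cone}
There is an $O(3)$-invariant elliptic tensor $\bC=|x|^{-\gamma}(\bC_0+O(\gamma))$, homogeneous of degree $-\gamma$, whose exponents on odd fields with real part in $[-3,2]$ are
\[
1-\beta,\qquad 1,\qquad -2+\gamma+\beta,\qquad -2+\gamma .
\]
The solutions of degree $-2+\gamma+\beta$ form a family $D_E$, $E\in\Sy$, and $E\mapsto\e(D_E)(x)$ is invertible for every $x\neq0$.
\end{lemma}

\begin{proof}
Take $\bC=|x|^{-\gamma}(\bC_0+t_1B_1+t_2B_2)$, where
\[
B_1(\e,\e')=\e_{rr}\operatorname{tr}\e'+\e'_{rr}\operatorname{tr}\e,\qquad B_2(\e,\e')=\e_{rr}\e'_{rr},\qquad \e_{rr}=\hat x\cdot\e\hat x .
\]
For $\gamma=t_i=0$ the exponents in question are $1$ and $-2$. The solutions are $Ex$ and $|x|^{-3}Ex$, with $E$ an arbitrary matrix. Each of the three irreducible types of $E$ gives an exponent $1+\lambda_E$ which is analytic in the parameters. By self-adjointness it also gives the exponent $-2+\gamma-\lambda_E$. Rotations are solutions, so $\lambda_E=0$ for skew $E$.

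For symmetric $E$, pair the first order perturbation equation with $E\hat x$ on the unit sphere. This gives
\[
|E|^2\,\partial_{t_i}\lambda_E=\fint_{S^2}B_i(E,\,E-3\hat x\odot E\hat x),
\]
where $\odot$ is the symmetrized product. The gradient in $(t_1,t_2)$ is $(-2,-\frac23)$ for $E=I$ and $(-\frac25,-\frac4{15})$ for $E\in\Sy_0$. These vectors are independent, so we can choose $t_i=O(\gamma)$ with $\lambda_E=-\beta$ for both types. Finally, the map $E\mapsto E-3\hat x\odot E\hat x$ has eigenvalues $1,-\frac12,-2$, and its invertibility persists.
\end{proof}

\begin{lemma}\label{core}
There is a smooth invariant elliptic tensor $\bA$, equal to $\bC$ outside a ball, such that the kernel of $\dv\bA\e(\cdot)$ in $\{\|\nabla v\|_\delta<\infty\}$ is an equivariant family $\psi_E$, $E\in\Sy_0$, with $\psi_E=c\,D_E+O(|x|^{-3})$ and $c\ne0$.
\end{lemma}

\begin{proof}
Extend $\bC$ smoothly and invariantly into the unit ball, staying close to $\bC_0$. The difference $\bC_0\e(v):\e(v)-|\nabla v|^2$ is the divergence of a field bilinear in $(v,\nabla v)$. By Hardy's inequality the energy is therefore coercive with respect to $\int\jx^{-\gamma}|\nabla v|^2$. For the same reason, adding $t\chi(|x|)\bC_0$ adds a nonnegative form plus a compact one.

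With $Y=\hat x\cdot E\hat x$, the field $Yx-(|x|-1)\nabla Y$ has strain $YI$ on the unit sphere, and $\bC_0I:I=-3$. Let $\chi\ge0$ be supported near that sphere. Then coercivity on the fields of type $\Sy_0$ is lost at some finite $t$. At that value there is an equivariant family $\psi_E$ of decaying solutions.

Suppose that the coefficient of $D_E$ in $\psi_E$ vanishes. For large $|x|$, $\psi_E$ is then a homogeneous solution close to a multiple of $\nabla(|x|^{-5}x\cdot Ex)$. On the unit sphere the strain of this field is $2E-20\hat x\odot E\hat x+Y(35\hat x\otimes\hat x-5I)$, which is injective in $E$. Add to $\psi_E$ a small multiple of $D_E$, cut off to vanish in a large ball. By (E1) the residual is $\dv P_E$, with $P_E$ small and supported in an annulus. By (E2) there is a small invariant elasticity tensor that maps the new strains to $-P_E$. After adding it we have $c\ne0$.

It remains to remove any further kernel. On the finite-dimensional kernel consider
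\[
Q_1(v)=\int\chi|\e(v)|^2,\qquad Q_2(v)=c_r\int\chi(|x|/r)\,|\Pi'_x\e(v)|^2 .
\]
The first cut-off is so wide that $Q_1>0$, and the second is supported in an annulus. Here $\Pi'_x$ sends $\e(D_E)(x)$ to the traceless part of $E$. For suitable $c_r$, as $r\to\infty$, $Q_2(v)$ tends to the squared norm of the traceless part of the $D$-coefficient of $v$. So for large $r$ the top eigenspace of $Q_2$ relative to $Q_1$ is a single copy of $\Sy_0$, with $c\ne0$. Add $t(Q_1-t'Q_2)$ to the energy, with $t$ small. The Lyapunov--Schmidt reduction gives the symmetric invariant matrix $Q_1-t'Q_2+O(t)$. We choose $t'$ so that its kernel is the continuation of this copy.
\end{proof}

We normalize $\psi_E$, and choose a radial $\chi_*\in C_c^\infty$, so that
\[
\int\psi_E\cdot\psi_F=\int\chi_*\psi_E\cdot\psi_F=E:F .
\]
Define $Z(v)\in\Sy_0$ by $Z(v):E=\int\chi_*\psi_E\cdot v$. We consider the problem of finding $v$ and $\ell\in\Sy_0$ such that
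\begin{equation}\label{bord}
\int(\bA+\bB)\e(v):\nabla\phi+\ell:Z(\phi)=\int F:\nabla\phi\quad\text{for all }\phi,\qquad Z(v)=z,
\end{equation}
where the test fields have compact support.

We also need its finite element version. Let $\mathcal T_0$ be the image of the Kuhn triangulation of $\Z^3$ under $x\mapsto x+k_0(x_1+x_2+x_3)(1,1,0)$, where $k_0$ is a large absolute integer. A \emph{fine mesh} is obtained by mapping the vertices of $\mathcal T_0$ by an odd diffeomorphism $\Theta$ such that
\[
|D\Theta-hI|\le h/100,\qquad |D^2\Theta|\le Ch^2/\jx,\qquad h=h(x)\le h_0\jx,
\]
with $h_0$ small. We write $\mathcal I$ for piecewise affine interpolation. H\"older seminorms of piecewise constant fields are computed at the barycenters.

\begin{proposition}\label{lin}
Let $\|\bB\|_\gamma\le C\eta$. Then the following assertions hold.
\begin{enumerate}
\item[(a)] For $\rho\in\{\delta,\frac{11}4\}$, problem \eqref{bord} is uniquely solvable, and $\|\nabla v\|_\rho+|\ell|\le C(\|F\|_{\rho+\gamma}+|z|)$.
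\item[(b)] On $\R^3\setminus\{0\}$, with $|x|$ in place of $\jx$, the operator $\dv(\bC+\bB)\e(\cdot)$ is an isomorphism for each of the gradient bounds $|x|^{-11/4}$ and $\min(|x|^{-9/10},|x|^{-11/4})$.
\item[(c)] Assertion (a) with $\rho=\delta$ holds for piecewise affine $v,\phi$ on any fine mesh, uniformly in the mesh.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\eta$ is small, we may take $\bB=0$. By Lemma \ref{cone} no exponent corresponds to a weight $\rho\in(\beta,3-\gamma-\beta)$. This gives (b). It also shows that in this range the kernel and cokernel of $\dv\bA\e(\cdot)$ are both spanned by the $\psi_E$, which gives (a). The same holds with H\"older exponent $\frac12$.

For (c), consider first a constant elliptic tensor on an affine image of $\mathcal T_0$. By Plancherel's theorem its form is coercive on piecewise affine fields. Hence the map from $F$ to the difference quotients of $v$ is a Mikhlin multiplier on the lattice, and it is bounded in $C^\alpha$. Freezing the coefficients and the mesh gives interior Schauder estimates on the balls $B(x,c\jx)$.

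To construct a solution, split $F$ by a partition of unity subordinate to such balls. Solve the frozen problems, cut off the solutions and add them. The residual has two parts. The first is at most a small multiple of $F$. The second comes from the derivatives of the cut-offs. It consists of a Lipschitz stress and a bounded body force, so it can be written as a weighted $C^{1/2}$ stress. We remove it, and correct $Z(v)$, by (a) and interpolation, at the price of an error $O(h_0^{1/2-\alpha})$. A Neumann series now gives a bounded right inverse.

For uniqueness, take normalized solutions of the homogeneous problem with $h_0\to0$. By the interior estimates, $|\ell|+\sup\jx^{\delta-1}|v|$ is bounded below. After rescaling we obtain a nonzero solution of the homogeneous problem in (a), or of the equation on the cone with weight $\delta$. Both are impossible.
\end{proof}

\section{A nonlinear medium which drives its core}\label{s3}

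Let $E_j(s)$, $j\ge0$, be unit circles in $\Sy_0$, parametrized by arclength. They depend only on the parity of $j$ and lie in two orthogonal planes. Near $E_0$ we use the coordinates $\zeta=(s,q)\in\R\times\R^4$ given by
\[
z(\zeta)=(1+q_0)E_0(s)+q',
\]
where $q'$ is orthogonal to the plane of $E_0$. Gradients of functions of $\zeta$ are taken in the Euclidean metric of $z$.

\begin{definition}\label{alg}
A function of $\e\in\Sy$ is \emph{algebraic} if it equals $P_0(\e,\mathbf t)$, where $\mathbf t$ solves $P_1(\e,\mathbf t)=0$, the maps $P_0,P_1$ are polynomial, and $\partial_{\mathbf t}P_1$ is invertible. A family is \emph{uniformly algebraic} if the degrees, the number of variables, the coefficients, $\e$, $\mathbf t$ and $(\partial_{\mathbf t}P_1)^{-1}$ are bounded.
\end{definition}

Such a function may have several branches. Below, the branch is always continued along with $\zeta$.

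\begin{proposition}\label{med}
There is $c_1>0$ with the following property. Let $\cH$ be smooth on $\cO=\R\times\{|q|\le c_1\}$, and let $\cH-s$ be $2\pi$-periodic in $s$. For large $r_0$ there are a number $\nu\asymp\vs$, smooth fields $y_\zeta$ for $\zeta\in\cO$, and an energy density
\[
W(x,\e)=\tfrac12\bA\e:\e+W_1(x,\e)+\chi^*(x)V(\Pi_x\e),
\]
defined on strain fields with $\|\e-\e(y_\zeta)\|_\delta\le 2M^3\vs$, such that the following hold.
\begin{enumerate}
\item[(a)] $W_1=0$ for $|x|<r_0/10$, $\|D^2W_1\|_\gamma\le\eta$, and $|D^3W_1|\le C\vs^{-1}|x|^{\beta-\gamma}$.
\item[(b)] $\chi^*\in C_c^\infty$ is fixed, $\int\chi^*=1$, and $\|\nabla V\|_{C^3}\le C\vs$. On the support of $\chi^*$ the linear maps $\Pi_x$ satisfy $\Pi_x\e(\psi_E)=E$ and $\Pi_x\e(y_\zeta)=z(\zeta)+o(1)$.
\item[(c)] $Z(y_\zeta)=z(\zeta)$, $\|\nabla\partial_\zeta y_\zeta\|_{11/4}\le C$, and
\begin{equation}\label{fam}
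\dv\big(\bA\e(y_\zeta)+DW_1(x,\e(y_\zeta))\big)=\chi_*\psi_{\ell_1(\zeta)},\qquad \ell_1-\nabla V=\nu\nabla\cH+o(\vs).
\end{equation}
\item[(d)] For fixed $r_0$, the functions $\e\mapsto\jx^{\gamma+2\beta}W(x,\jx^{-\beta}\e)$ are uniformly algebraic.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1 (A path of displacements and stresses).} Let $n$ be a large integer and let $\tau>0$ be small in terms of $n$. Put $\omega_j=n^{-j}$ and $r_j=r_0n^{j/a}$. Take a radial partition of unity $(\chi_j)_{j\ge0}$ such that $\chi_0$ is supported in $|x|<r_1$, and $\chi_j$ in $r_{j-1}<|x|<r_{j+1}$ for $j\ge1$. We can arrange that $|x|^k|\nabla^k\chi_j|\le C_k/\log n$ for $k\ge1$. Set
\[
Y_j=\omega_j^{-1}\chi_j\,\psi_{E_j(\omega_js)} .
\]
By (E1) we correct $\bA\e(Y_j)$, on the support of $\nabla\chi_j$, to a divergence-free stress $\sigma_j$ which is equivariant in $E_j(\omega_js)$. By (E2) the mean in $s$ of $\sigma_j:\partial_s\e(Y_j)$ vanishes at every $x$.

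Let $P_*$ be a multiple of $\chi(|x|/r_0)\,\e(\psi_{E_0'(s)})$, supported in $r_0/4<|x|<r_0/2$, with $\int P_*:\e(\psi_{E_0'(s)})=-\tau\vs$. The mean in $s$ of this integrand can be written as $-\tau\vs\dv J$. Here $J$ is smooth and odd, vanishes for $|x|<r_0/5$, and equals $x/(4\pi|x|^3)$ for $|x|>r_0$.

Let $\Sigma_j=(\Delta\varphi_j)I-D^2\varphi_j$, where $\varphi_j$ equals $|x|^2/4$ on an annulus containing the support of $\chi_jJ$ and is cut off in a slightly larger annulus. Then $\dv\Sigma_j=0$, and $\Sigma_j=I$ on the support of $\chi_jJ$. Define
\begin{align*}
Y&=\sum_j\big(Y_j+\sqrt\tau\,r_j^{\gamma+\beta}\omega_j^{-1}\chi_jJ\sin2\omega_js\big),&\Gamma&=\e(Y),\\
\sigma&=\sum_j\big(\sigma_j+\sqrt\tau\,\vs\,r_j^{-\gamma-\beta}\Sigma_j\cos2\omega_js\big),&P&=\sigma+P_*-\bA\Gamma .
\end{align*}
At each $x$ these are trigonometric polynomials in $s$, of bounded degree in the lowest frequency present. We have $\dv\sigma=0$, and $P=0$ for $|x|<r_0/10$. The frequencies $\omega_j,2\omega_j$ are all distinct. Hence
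\begin{equation}\label{work}
\text{mean in $s$ of }\ P:\partial_s\Gamma\ =\ \tau\vs\sum_j\dv(\chi_jJ)-\tau\vs\dv J=0 .
\end{equation}
Since $|\sum_j\chi_jE_j'|\ge\frac12$, Lemmas \ref{cone} and \ref{core} give, for $|x|\ge r_0/10$,
\begin{equation}\label{rates}
\begin{gathered}
|\partial_s\Gamma|\asymp|x|^{-a-\beta},\qquad
|x|^\gamma|\partial_sP|\le\Big(\frac C{\log n}+C_n\sqrt\tau\Big)|x|^{-a-\beta},\\
|\Gamma|+|x|^\gamma|P|\le C_n\vs|x|^{-\beta}.
\end{gathered}
\end{equation}
The upper bounds are preserved by applying $|x|\nabla$.

\emph{Step 2 (The energy $W_1$).} By \eqref{work}, $P:\partial_s\Gamma=\partial_sw_0$ for a trigonometric polynomial $w_0(x,s)$ of mean zero. For $|\e-\Gamma(x,s)|\le c_n\vs|x|^{-\beta}$ let $\theta$ be the root near $s$ of $(\e-\Gamma(x,\theta)):\partial_s\Gamma(x,\theta)=0$. Put
\[
W_1(x,\e)=w_0(x,\theta)+P(x,\theta):(\e-\Gamma(x,\theta)).
\]
At $\e=\Gamma$ we have $DW_1=P$ and $|D^2W_1|\le C|\partial_sP|/|\partial_s\Gamma|$. So (a) follows from \eqref{rates} if $n$ is large and $\tau,c_n$ are small. After rescaling, $W_1$ is uniformly algebraic: the auxiliary variables are the cosine and sine of the slowest phase.

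\emph{Step 3 (The equilibria).} We look for $y_\zeta=Y+\psi_{z(\zeta)-E_0(s)}+v$ with $Z(v)=0$. The first equation in \eqref{fam} is then a problem of the form \eqref{bord}, with data of norm $C(\tau+|q|)\vs r_0^{\beta/4}$. Let $\tau$ and $c_1$ be small compared with $c_n$. For $|q|\le2c_1$ the contraction principle gives a solution with
\[
\|\nabla v\|_\delta\le C(\tau+|q|)\vs r_0^{\beta/4}.
\]
Its $\zeta$-derivatives are $O(\vs r_0^{\beta/4})$ in the same norm. Since $M^3=o(r_0^{\beta/4})$, the neighborhood in the statement lies in the domain of $W_1$.

The fields $\partial_\zeta y_\zeta$ solve \eqref{bord} with $F=0$, so Proposition \ref{lin}(a) gives their decay. Testing the equation for one of them by another shows that the derivative of $\ell_1$ with respect to $z$ is symmetric. Thus the form $\ell_1:dz$ is closed.

Subtract $\sigma$ from the stress in \eqref{fam} and test with $\psi_E$. The term $\bA\e(y_\zeta-Y)$ drops out. The rest is supported in $|x|\ge r_0/10$ and gives $\|\ell_1\|_{C^4}\le C\vs$. Next take $q=0$ and test with $\partial_sY$. We have $(\bA+D^2W_1(\Gamma))\partial_s\Gamma=\partial_s\sigma+\partial_sP_*$, and therefore
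\[
\ell_1(s,0):E_0'(s)=-\int P_*:\partial_s\Gamma-\int\partial_sP_*:\nabla v+O(\tau^2\vs)=\tau\vs\big(1+O(\sqrt\tau)\big).
\]
Let $\nu$ be the mean in $s$ of this function.

\emph{Step 4 (The potential $V$).} The construction depends on $s$ only through the phases $(e^{i\omega_js})_j$, and it makes sense on the closure of this curve. By uniqueness, $\ell_1$ is continuous on that compact set. Its averages over the shifts $s\mapsto s+2\pi n^jk$, $k\in\Z$, therefore converge to $\ell_1$ in $C^3$ as $j\to\infty$. Each average, minus $\nu\nabla\cH$, is the gradient of a function periodic in $s$. Take $j$ large, and let $V$ approximate this function by a polynomial in $q$, $\cos\omega_js$ and $\sin\omega_js$. Finally, choose $\chi^*$ supported where $E\mapsto\e(\psi_E)(x)$ is injective, and let $\Pi_x$ be a smooth left inverse. This proves (b)--(d).
\end{proof}

\section{Networks of spikes}\label{s4}

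From now on $X=R_0x$ is the space variable of \eqref{eq}. We put
\[
R=R_0\jx,\qquad\Lambda=R^\beta,\qquad\kappa=\Lambda^{-k_2},\qquad D=(r_0^2R_0^2+|X|^2)^{2\beta}.
\]
For fixed $r_0$ we have $D\asymp\Lambda^4$. In this section constants may depend on $r_0$. We write $\Lambda^*$ for any power of $\Lambda$ whose exponent is an absolute constant; in particular it does not depend on $k_1,k_2$.

\subsection{Reduction to the motion of the centers}
Let $U>0$ be the radial ground state of $\Delta U-U+U^3=0$ in $\R^3$. The kernel of $\Delta-1+3U^2$ is spanned by the $\partial_kU$ \cite{Kw}. Put $\mu=\int(\partial_1U)^2$ and $\mathsf k=-(U^3*U)'$. Since $(1-\Delta)(U^3*U)=U^3*U^3$, we have
\[
\mathsf k(r)=c\,(1+1/r)\,e^{-r}/r+O(e^{-2r}),\qquad c>0,
\]
and this expansion can be differentiated. Define $L=L(X)$ by $\mathsf k(L)=\kappa$.

A \emph{network} consists of points $\xi_i^0$, signs $\iota_i=\pm1$, and a set of pairs $i\sim j$ called \emph{bonds}. We require that bonds have length $L+O(1)$, that they form no triangle, and that all other pairs are at distance at least $1.3L$. A configuration $\xi$ is \emph{admissible} if each $\xi_i-\xi_j$ differs from $\xi_i^0-\xi^0_j$ by at most $|\xi^0_i-\xi^0_j|/100$, and by at most $1$ on bonds. The force on the spike $i$ is
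\[
f_i(\xi)=\sum_{j\sim i}\iota_i\iota_j\,\mathsf k(|\xi_j-\xi_i|)\frac{\xi_j-\xi_i}{|\xi_j-\xi_i|}.
\]
Let $e_{ij}=\exp(-|\xi^0_i-\xi^0_j|/100)$. We write $g_i=O_1(t)$ if $g_i(\xi)$ is translation invariant, $|g_i|\le t$ and $|\partial_{\xi_j}g_i|\le te_{ij}$.

\begin{proposition}\label{cm}
For large $R_0$ there are $C^1$ maps $\Phi_i=O_1(\kappa^{0.8})$, with values in $e^{-0.9\langle\cdot\rangle}H^4$, and $F_i$, with values in $\R^3$, such that every admissible solution of $\dot\xi=F(\xi)$ gives a solution
\begin{equation}\label{ans}
u=\sum_i\iota_i\,(U+\Phi_i(\xi))(X-\xi_i)
\end{equation}
of \eqref{eq}. Moreover,
\begin{gather}
\mu F_i=f_i+O_1(\kappa^{1.1}),\label{ode}\\
(\mathsf MF)_i:=\mu_iF_i+\sum_j\mu_{ij}(F_j-F_i)=f_i+\sum_{J\ni i}E_{i,J}.\label{mom}
\end{gather}
Here $\mu_i=\mu I+O_1(\kappa^{0.7})$ is a symmetric matrix, $|\mu_{ij}|\le\kappa^{0.7}e_{ij}$, and $J$ runs over sets of at most four indices. The last terms satisfy $E_{i,J}=O_1(\kappa^{1.1}e^{-\operatorname{diam}J/100})$ and $\sum_{i\in J}E_{i,J}=0$.
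\end{proposition}

\begin{proof}
Write $u=\sum u_i$, with $u_i=\iota_i(U+\varphi_i)(X-\xi_i)$ and $\varphi_i\perp\nabla U$. It suffices to solve
\begin{equation}\label{split}
\partial_tu_i=\Delta u_i-u_i+u_i^3+3u_i^2\sum_{j\ne i}u_j+6\,{\sum_{\{j,k\}}}'u_iu_ju_k .
\end{equation}
In the last sum each triple is assigned to the vertex opposite its longest side in the reference configuration, and ties are shared equally. With this choice every coupling term is bounded by $e^{-0.9|X-\xi_i|}e^{-0.88\operatorname{diam}J}$, where $J$ is its set of indices. Unless $J$ is a bond, $\operatorname{diam}J\ge1.3L$.

In the variables $(\xi_i,\varphi_i)$ the linear part of \eqref{split} is a product of copies of $0\oplus(\Delta-1+3U^2)$. The second factor has an exponential dichotomy on the weighted space. Cut off each coupling term, in its relative positions, slightly outside the admissible set. The nonlinearity is then of class $C^{1,1/2}$ from the $\ell^\infty$ product of weighted $H^4$ spaces to that of weighted $H^{5/2}$ spaces, with small Lipschitz constant. The Lyapunov--Perron method \cite[Chapter 6]{He} gives a $C^1$ invariant graph $\varphi_i=\Phi_i(\xi)$. Its fixed point map is also a contraction for the weights $\kappa(\xi_i^0)^{-0.8}$ and $e_{ij}^{-1}$, with $j$ fixed. This gives the bounds on $\Phi_i$. Projection onto $\nabla U$ gives \eqref{ode}.

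For \eqref{mom}, multiply \eqref{split} by $-\nabla u$ and integrate. The left side is $(\mathsf MF)_i$, with $\mu_i=\int\nabla u\otimes\nabla u_i$, which is symmetric by integration by parts. The $\mu_{ij}$ come from $\dot\Phi_i=\sum_j\partial_{\xi_j}\Phi_i\,(F_j-F_i)$. On the right side, group the monomials by their set $J$ of indices. For every finite subfamily we have $\int(\Delta u-u+u^3)\nabla u=0$. By induction on $|J|$, the terms belonging to $J$ therefore sum to zero over $i\in J$. The leading term for a bond is the bond force, and the remainders obey the stated bounds.
\end{proof}

\subsection{Frameworks of springs}
For an edge with ends $X_k,X_l$ and displacements $v_k,v_l$, we call $l_{kl}=(X_k-X_l)\cdot(v_k-v_l)$ its \emph{elongation}. The six elongations of a tetrahedron are linear coordinates for its strain. Linear relations between elongations are invariant under affine maps.

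\begin{lemma}\label{frame}
Let a uniformly algebraic family be given. One can add finitely many nodes and edges to each tetrahedron of $\mathcal T_0$, periodically and symmetrically about $0$, so that each member of the family is a uniformly nondegenerate critical value of
\[
\sum_{\text{\rm edges}}(a_el_e^2+b_el_e^3)
\]
with respect to the displacements of the new nodes. The coefficients are bounded, the nodes are rational, and all edges make an angle less than $1/100$ with the line $\R(1,1,0)$.
\end{lemma}

\begin{proof}
The function in Definition \ref{alg} is a nondegenerate critical value of $P_0+\lambda\cdot P_1$ in $(\mathbf t,\lambda)$. Introducing a new variable $t$ for a polynomial $P_2$, by adding a term $\lambda(t-P_2)$, preserves this property. In this way we introduce products, and then linear forms. We arrive at a quadratic form plus a combination of cubes of single variables; the constant and linear terms are treated at the end.

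A new node joined to three vertices of the tetrahedron provides three free elongations. We give the unused ones the energy $l_e^2$. Next let a node $X_0=\sum_1^4\omega_kX_k$, with $\sum\omega_k=1$, be joined to four earlier nodes. Its elongations satisfy the single relation
\[
\sum_k\omega_kl_{0k}=l_\omega:=\sum_{k<m}\omega_k\omega_ml_{km}.
\]
Give three of its edges a large stiffness. By the choice of the fourth stiffness, eliminating $X_0$ then leaves any prescribed multiple of $l_\omega^2$ in a bounded range. The coefficient of $\omega_1^2\omega_2\omega_3$ in $l_\omega^2$ is $2l_{12}l_{13}$. So finitely many such nodes, chosen generically in any prescribed open sets, produce any multiple of the product of the elongations of two adjacent edges.

We place all variables on edges through the vertex $1$, so that all their products are available. An elongation such as $l_{23}$ is copied to an edge $l_{j1}$ by the term $l_{j2}(l_{j1}-l_{23})$. A variable equal to $1$ is the nondegenerate critical point of $2t^3-3t^2$; it supplies the linear terms, and the additive constant is immaterial.

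Finally, in the Kuhn coordinates we put the new nodes in tiny balls along a short segment through the centroid in the direction $(1,1,1)$. Every edge vector $v$ then satisfies $|v_1+v_2+v_3|\ge c|v|$, with $c$ absolute. The angle condition follows from the choice of $k_0$.
\end{proof}

\subsection{Realization by spikes}
Our networks are symmetric under $X\mapsto-X$, with a spike at $0$, and we consider only symmetric configurations. Some of the points $\xi^0_i/R_0$ will be the vertices of a fine mesh. We let $y(x)$ be the piecewise affine field with $\xi_i-\xi_i^0=R_0^{1-\beta}y$ at these vertices. We write $f'$ for the family of forces on all other spikes, and set
\[
\langle h,\phi\rangle=R_0^{\gamma+\beta-2}\sum_ih_i\cdot\phi(\xi_i^0/R_0).
\]
For a quantity $g_i$ indexed by spikes, $|g|$ denotes the function which on each tetrahedron equals the maximum of $|g_i|$ over that tetrahedron and its neighbors. We put $\K g(X)=\sup_{X'}e^{-\operatorname{dist}(X,X')}g(X')$, the distance being counted in tetrahedra. Along a curve of configurations, $d=|g|$ with $g_i=\max_{j\sim i}|\dot\xi_j-\dot\xi_i|$.

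\begin{proposition}\label{net}
For large $R_0$ there is a network with the following property. Let
\begin{equation}\label{tube}
Z(y)=z(\zeta),\qquad\|\nabla(y-\mathcal Iy_\zeta)\|_\delta\le M^3\vs,\qquad|f'|\le\Lambda^{-k_1}\kappa .
\end{equation}
Then there is a locally unique admissible configuration with these $y$ and $f'$, depending smoothly on them. For all compactly supported piecewise affine $\phi$,
\begin{equation}\label{law}
\langle f,\phi\rangle=-\int\big(DW(x,\e(y))+\mathcal R\big):\nabla\phi\,dx,\qquad|\mathcal R|\le\Lambda^{-1/2}\jx^{-\gamma-\beta}.
\end{equation}
Along any curve of such configurations,
\begin{equation}\label{dlaw}
|\dot{\mathcal R}|\le\jx^{-\gamma}\K\big(\Lambda^{-1/2}|\nabla\dot y|+\Lambda^*|\dot f'|/\kappa\big),\qquad d\le\Lambda^*\K\big(|\nabla\dot y|+|\dot f'|/\kappa\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1 (The graph).} Apply Lemma \ref{frame} to the family in Proposition \ref{med}(d), allowing for bounded linear changes of $\e$ and bounded factors. Dilate the framework so that its nodes lie in $\Z^3$. Join every other point of $\Z^3$ to three non-collinear mesh vertices, respecting the angle condition, by edges with energy $l_e^2$. All edges so far are called \emph{springs}. Add the edges of the cubic lattice, with zero energy, and call them \emph{spines}.

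Move the nodes other than mesh vertices by a small generic odd perturbation, periodic under a large even multiple of the mesh lattice. Distinct edges then meet only at common ends, and the three springs at each added node are independent. Moreover, no two non-parallel springs at a node are coplanar with a vertical spine at that node.

Finally, map the nodes by the inverse of $X\mapsto X/D(X)$. On each period this map is affine up to a relative error $O(D/R)$, and it changes angles by $O(\beta)$. The mesh becomes a fine mesh. The preceding properties are affine invariant, so they hold uniformly.

Strains will be of order $\Lambda^{-1}$, and edge forces of order $D^2R^{-\gamma-\beta}\asymp\kappa\Lambda^{-9/4}$. Thus an edge with relative extension $t$ must carry the force
\begin{equation}\label{target}
\kappa\Lambda^{-9/4}\big(a_e'\Lambda t+b_e'\Lambda^2t^2\big),
\end{equation}
with bounded coefficients given by Lemma \ref{frame}.

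\emph{Step 2 (Bars).} A \emph{bar} is a chain with an even number of bonds and positive end spikes. Its signs are either equal or alternating. We replace each edge by several parallel bars, with bond lengths $L+\rho_k$. At extension $t$ their total force, divided by $\mathsf k(L(1+t))$, tends in $C^3$ to
\[
\sum_k\pm e^{-\rho_k(1+t)}\qquad(L\to\infty).
\]
We first arrange that the $2$-jet of this sum at $t=0$ vanishes. For a spring, take two bars of each kind for each of three distinct large values of $\rho$. For a spine, take one \emph{main bar} with equal signs and $\rho=0$. Add three groups of \emph{companions}, with even multiplicities and with $\rho$ near $\rho_*$, $\rho_*+1$, $\rho_*+2$, where $\rho_*$ is a large absolute constant. A Vandermonde system gives real multiplicities for which the jet vanishes. We round them and correct the three values of $\rho$.

In both cases the jet depends submersively on three values of $\rho$, again by Vandermonde. We can therefore adjust these values so that the exact force has the $2$-jet \eqref{target}. Then we round the number of bonds in each bar to an even integer. This changes the bond lengths by $O(L^2/D)$.

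\emph{Step 3 (Junctions).} Only the six main bars meet at a node. Every other bar ends at a spike of a nearly perpendicular main bar, a bounded number of bonds from the node. Half the bars of an edge are attached on each side of the node, in mirror positions, and in the same order at both ends of the edge.

Companions in the directions $\pm\mathbf e_k$ are attached to the main bars in the directions $\pm\mathbf e_{k+1}$ (cyclically), between $t_0$ and $2t_0$ bonds from the node, with $t_0$ large. Equal companions of opposite directions are attached consecutively. Their forces nearly cancel, so the main bars bend by arbitrarily small angles if $\rho_*$ is large and the perturbation in Step 1 is small. The three families of companions lie near the mutually disjoint lines $(\R,\pm t,0)$, $(0,\R,\pm t)$ and $(\pm t,0,\R)$, where $t\in[t_0L,2t_0L]$.

The bars of a spring $e$ are attached to the vertical main bars, between $t_e$ and $2t_e$ bonds from the node. Here $t_0\ll t_e\ll t_{e'}\ll\cdots$ over the finitely many classes of springs. At the scale $t_eL$, the bars attached earlier look like rays from the node. The bars of $e$ miss the earlier springs by the non-coplanarity in Step 1. They miss the spines and companions because their direction is near $\pm(1,1,0)$. We choose the values of $\rho$ for the springs last, so large that the further bending is negligible.

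Adjacent bonds now make angles close to $\pi/2$ or $\pi$. Away from their points of attachment, distinct bars are more than $2L$ apart. This gives the separation required of a network.

\emph{Step 4 (Statics).} Prescribe the positions of the nodes, with relative displacements $O(D/\Lambda)$, and the forces $f_i$ on all other spikes. Cutting the middle bond of every bar splits the bond graph into finite trees, one for each node. So every bond force is a sum of some of the $f_i$ and of the forces $\mathsf F_k$ in the middle bonds. The bond vector is a smooth function $b$ of the bond force, with $|Db|\le CL/\kappa$ and $|Db^{-1}|\le C\kappa$. For a bar with $n_k$ bonds between nodes $X,X'$, summing the bond vectors gives
\[
n_kb(\mathsf F_k)=X'-X+O(L)+O(\Lambda^*|f'|/\kappa).
\]
The term $O(L)$ comes from the junctions and is a smooth function of the nearby $\mathsf F_m/\kappa$. Since $n_k\asymp D/L$, the contraction principle solves this system. We define $\xi^0$ to be the solution with undisplaced nodes and $f_i=0$ on all other spikes. Bond vectors differ from their reference values by $o(1)$. Along a bar, the displacements differ by $o(1)$ from the linear interpolation of those of the nodes. So the configurations are admissible.

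The total force along an edge differs from \eqref{target} by three errors. The Taylor remainder is $O(\kappa L^3\Lambda^{-3})$. Rounding and junctions contribute $O(\kappa L^4\Lambda^{-4})$. Linearizing the geometry costs $O(\kappa\Lambda^{-13/4})$. Relative to $\kappa\Lambda^{-9/4}$ all three are $O(\Lambda^{-2/3})$, and so are their derivatives with respect to displacements measured in units of $D/\Lambda$. The dependence on $f'$ has Lipschitz constant $\Lambda^*/\kappa$ in the same units.

By the nondegeneracy in Lemma \ref{frame}, a second contraction determines the nodes that are not mesh vertices. Summation by parts then gives \eqref{law}. Both contractions have finite range and small constant. They are therefore also contractions with the weights $e^{\pm\operatorname{dist}(X,\cdot)}$, which gives \eqref{dlaw}.
\end{proof}

\section{A priori estimates}\label{s5}

For a family of forces $h=(h_i)$ we set
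\[
\|h\|_{\rm f}=\sup\Lambda^{k_1}|h|/\kappa+\inf\Big\{\|F\|_{\delta+\gamma}:\ \langle h,\phi\rangle=\int F:\nabla\phi\ \text{ for all piecewise affine }\phi\Big\}.
\]
Let $g_\ell$ be the forces on the mesh vertices defined by $\langle g_\ell,\phi\rangle=\ell:Z(\phi)$. We begin with the static problem.

\begin{lemma}\label{stat}
Let $\zeta\in\cO$ and $\|h\|_{\rm f}\le M^2\vs$. There is a unique pair $(\xi,\ell)$ satisfying \eqref{tube} and $f(\xi)=h+g_\ell$. It depends continuously on $(h,\zeta)$, and we write $\xi=\Xi(h,\zeta)$. Moreover $\|\nabla(y-\mathcal Iy_\zeta)\|_\delta\le C(\vs+\|h\|_{\rm f})$, and for $|E|\le1$,
\begin{equation}\label{torque}
\ell:E=\nu\nabla\cH(\zeta):E-\langle h,\mathcal I\psi_E\rangle+o(\vs).
\end{equation}
\end{lemma}

\begin{proof}
On the mesh, the H\"older part of a norm costs at most a factor $R^\alpha=\Lambda^{1/10}$. Also $\jx^{\delta-\beta}\le\Lambda^{1/4}$. By \eqref{law} and \eqref{dlaw}, the norm $\|\mathcal R\|_{\delta+\gamma}$ and its Lipschitz constant in $y$ thus tend to $0$ as $R_0\to\infty$. So does the error from interpolating $y_\zeta$.

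Subtract \eqref{fam} from \eqref{law}. For $v=y-\mathcal Iy_\zeta$ we obtain the discrete problem \eqref{bord}, with data $O(\vs+\|h\|_{\rm f})$ and a nonlinearity of Lipschitz constant $C\eta$. Proposition \ref{lin}(c) gives the first assertions.

Now test with $\mathcal I\psi_E$. The term $\bA\e(v)$ contributes $o(\vs)$. The increment of $DW_1$ is supported in $|x|\ge r_0/10$ and contributes at most $Cr_0^{-\beta/4}M^2\vs=o(\vs)$. The term containing $V$ contributes $-\nabla V:E+o(\vs)$. With \eqref{fam}, this proves \eqref{torque}.
\end{proof}

For the degree argument we add an artificial velocity in the core. Let $\varrho(X)$ be $\mu$ times the mean number of spikes per unit volume near $X$. It is comparable, with absolute constants, to $\varrho(0)D(0)^2L(0)/(D^2L)$. Moreover $\varrho/\varrho(0)=1+o(1)$ for bounded $x$. Put
\[
T_0=\varrho(0)R_0^{2+\gamma},\qquad\mathsf v(X)=R_0^{1-\beta}T_0^{-1}\jx^{-7/4}\le\kappa/R .
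\]
We call $\tilde t=\nu t/T_0$ the \emph{slow time}. Let $\mathcal Z(\tilde t,\zeta)$ be a vector field on $\cO$, bounded in $C^1$ by a fixed constant. We consider
\begin{equation}\label{ctl}
\dot\xi=F(\xi)+G,\qquad G_i=\nu\,\mathsf v(0)\,(\chi_*\psi_{\mathcal Z-\nabla\cH})(\xi^0_i/R_0).
\end{equation}
For $\mathcal Z=\nabla\cH$ this is the true equation. Velocities are measured in the Morrey norm
\[
\|w\|_{\rm v}=\sup_B\frac1{\mathsf v_B}\Big(\fint_B|w|^2\Big)^{1/2},\qquad B=B(X,\rho),\quad\Lambda^{k_1}\le\rho\le\frac R{100},\quad\mathsf v_B=\mathsf v(X)\Big(\frac R\rho\Big)^\beta .
\]

\begin{lemma}\label{dyn}
Let $\xi(t)$ be an entire solution of \eqref{ctl}. Suppose that it satisfies \eqref{tube} with $\zeta(t)\in\cO$ continuous, and that $\|\dot\xi(t)\|_{\rm v}\le M\vs$. Then for all $t$,
\begin{equation}\label{conc}
\|\dot\xi\|_{\rm v}+\|f\|_{\rm f}\le C\nu,\qquad\zeta(t+T_0)-\zeta(t)=\nu\big(\mathcal Z(\tilde t,\zeta(t))+o(1)\big).
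\end{equation}
\end{lemma}

\begin{proof}
Write $w=\dot\xi$, $\mathsf w=\nu+\sup_t\|w\|_{\rm v}$ and $p=\mathsf M(w-G)$. Let $\mathbf c(X,t)$ be the piecewise affine interpolant of $w$ at the mesh vertices.

\emph{Step 1 (The friction forces).} The smallest balls in the norm give
\begin{equation}\label{pt}
|w|\le\Lambda^{2k_1}\kappa/R .
\end{equation}
The measure $\sum|p_i|\delta_{\xi_i^0}$ gives each ball $B$ mass at most $C\mathsf w\varrho\,\mathsf v_B\rho^3$. Apply $\nabla\Delta^{-1}$ to $\sum p_i\delta_{\xi_i^0}$ and average over tetrahedra. The usual Morrey estimate gives $\|p\|_{\rm f}\le C\mathsf w$.

Since $\sum_{i\in J}E_{i,J}=0$, integration of $\nabla\phi$ along segments represents the last term of \eqref{mom} by a stress $\mathcal S$ with
\begin{equation}\label{S}
|\mathcal S|\le\Lambda^*\kappa^{1.1},\qquad|\dot{\mathcal S}|\le\Lambda^*\kappa^{1.1}\K d .
\end{equation}
Hence $\|f-p\|_{\rm f}=o(\vs)$ and $\|f\|_{\rm f}\le C\mathsf w$. So Lemma \ref{stat} applies with $h=f$ and $\ell=0$. We also have $|\dot\zeta|\le C\mathsf w/T_0$, and therefore $|\dot G|\le C\nu\mathsf w\,\mathsf v(0)/T_0$.

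\emph{Step 2 (Accelerations are small).} To each ball $B$ attach the cylinders $Q$ of duration $T_B=\varrho R^\gamma\rho^2$. Then $\rho^2\le\kappa T_B\le\Lambda^*\rho^2$. Define
\[
[g]=\sup_Q\frac\rho{\mathsf v_B}\Big(\fint_Qg^2\Big)^{1/2},\qquad\mathsf b=[\nabla\mathbf c]+\mathsf w .
\]
The operator $\K$ is bounded for $[\Lambda^j\,\cdot\,]$, for each fixed $j$. In the absorption arguments below one first replaces the factor $\rho$ by $\min(\rho,\bar\rho)$, which makes the norms finite, and then lets $\bar\rho\to\infty$.

By \eqref{ode}, $\mu\dot w=\dot f+\mu\dot G+O(\Lambda^*\kappa^{1.1}\K d)$. Here $\dot f_i=\sum_{j\sim i}K_{ij}(w_j-w_i)$, with symmetric matrices $K_{ij}=K_{ji}$ satisfying $|K_{ij}|\le\Lambda^*\kappa$ and $|\dot K_{ij}|\le\Lambda^*\kappa d$. Multiply by $\chi^2\dot w_i$, where $\chi$ is a cut-off adapted to $Q$. Sum by parts over the bonds and integrate by parts in $t$. In the term containing $\nabla\chi$ use the crude bound $|\dot w|\le\Lambda^*\kappa\K d+|\dot G|$. We obtain
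\[
\int_Q|\dot w|^2\le\Lambda^*\int_{2Q}\Big(\frac{\kappa^2}\rho+\kappa\sup_{2Q}d+\kappa^{2.2}\Big)(\K d)^2+\Lambda^*\int_{2Q}|\dot G|^2 .
\]
By \eqref{pt} the bracket is at most $C\kappa^2\Lambda^{-k_1}$. Combining this with \eqref{dlaw} and absorbing, we find an absolute $j_0$ such that
\begin{equation}\label{acc}
[\Lambda^{-j_0}d]+\big[\Lambda^{k_1/2-j_0}(|\dot w|+|\dot f|)/\kappa\big]\le C\mathsf b .
\end{equation}
Since $|\dot d|\le C\K|\dot w|$, integration in time also gives
\begin{equation}\label{supd}
\sup_t\fint_B(\Lambda^*d)^2=o(1)\,\mathsf b^2\mathsf v_B^2 .
\end{equation}

\emph{Step 3 (The energy inequality).} Differentiate \eqref{mom} and \eqref{law} in time. For piecewise affine $\phi(X)$,
\begin{equation}\label{par}
\sum_i\dot p_i\cdot\phi(\xi^0_i)+\int\big(R_0^{-\gamma}D^2W(x,\e(y))\,\e(\mathbf c)+\mathcal E\big):\nabla\phi\,dX=0 .
\end{equation}
By \eqref{dlaw}, \eqref{S} and \eqref{acc}, $[R^\gamma\mathcal E]=o(\mathsf b)$. Furthermore $p_i=\mu_i(\mathbf c(\xi^0_i)-G_i)+\tilde p_i$, where $|\tilde p|\le\Lambda^*\K(d+|\nabla G|)$.

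Take $\phi=\mathcal I(\chi^2\mathbf c)$. Since $\mu_i$ is symmetric, the main part of the first term is a time derivative, up to the usual term in $\partial_t\chi$. To the second term we apply G\aa rding's inequality. We integrate the term containing $\tilde p$ by parts in $t$. The remaining integrands are bounded by
\[
\Lambda^*\Big(\K(d+|\nabla G|)+\frac{|\mathbf c|}\rho\Big)\Big(|\dot w|+\frac{|\mathbf c|}{T_B}\Big),\qquad\Lambda^*\kappa^{0.7}(\K d)(|\mathbf c|+|G|)|\mathbf c|,\qquad C\varrho|\dot G||\mathbf c| .
\]
Their means over $Q$ are $o(1)R^{-\gamma}\rho^{-2}\mathsf b^2\mathsf v_B^2$, by \eqref{acc}, by \eqref{pt} and by Step 1 respectively. Using \eqref{supd} at the final time, and also to replace $\mathbf c$ by $w$, we get
\begin{equation}\label{cac}
\sup_t\fint_B|w|^2+\rho^2\fint_Q|\nabla\mathbf c|^2\le C\fint_{2Q}|\mathbf c|^2+o(1)\,\mathsf b^2\mathsf v_B^2,
\end{equation}
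where the supremum is over the times of $Q$. In particular $\mathsf b\le C\mathsf w$.

\emph{Step 4 (Limit equations).} Take any sequence of solutions and cylinders, with $r_0\to\infty$. Rescale space by $\rho$, time by $T_B$, and $\mathbf c$ by $\mathsf w\mathsf v_B$. By \eqref{par}, \eqref{cac} and the Aubin--Lions argument, a subsequence converges strongly in $L^2_{\rm loc}$ to a solution of
\[
m\,\partial_t\mathbf c=\dv\bA_\infty\e(\mathbf c),\qquad t\in\R,
\]
where $m>0$ is the limit of the rescaled densities.

The tensor $\bA_\infty$ does not depend on $t$. This is clear where $|x|<r_0/10$. Elsewhere $\e(y)-\e(y_\zeta)=o(\vs|x|^{-\beta})$. By Proposition \ref{med}(c), during a time $T_B$ the strain $\e(y_\zeta)$ changes by at most $CM\vs|x|^{2+\gamma-11/4}=o(\vs|x|^{-\beta})$. The bound on $D^3W_1$ gives the claim. There are three cases.

(i) $\rho/R\to0$. The coefficients are constant, and $\fint_{B_r}|\mathbf c|^2\le Cr^{-2\beta}$ for all $t$ and all $r\ge1$. Interior estimates on large cylinders give $\mathbf c=0$.

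(ii) $\rho\asymp R$ and $R/R_0\to\infty$. Center the rescaling at the origin. The equation holds on $\R^3\setminus\{0\}$, with $\bA_\infty=\bC+\bB$ and $m\le C(1+|x|^{-8\beta})$. Interior estimates give $|\mathbf c|+|x||\nabla\mathbf c|\le C|x|^{-7/4}$. After mollifying in $t$, the same bound holds for all time derivatives. Near $0$, the field $m\partial_t\mathbf c$ is then the divergence of a stress $O(|x|^{-3/4-8\beta})$. Proposition \ref{lin}(b), applied to $\chi\mathbf c$, gives $|\nabla\mathbf c|\le C|x|^{-9/10}$ near $0$. Hence $\int m|\mathbf c|^2$ is bounded in $t$, and integration by parts is justified:
\[
\frac{d^2}{dt^2}\int m|\mathbf c|^2=4\int m|\partial_t\mathbf c|^2 .
\]
A bounded convex function on $\R$ is constant. So $\partial_t\mathbf c=0$, and $\mathbf c=0$ by Proposition \ref{lin}(b).

(iii) $\rho\asymp R\asymp R_0$. We may use $R_0$, $T_0$ and $\mathsf w\mathsf v(0)$ as units. Then $m=1$ and $\bA_\infty=\bA$. The same convexity argument and Lemma \ref{core} give $\mathbf c=\psi_E$, with $E$ independent of $t$. Applying $Z$ shows that $E$ is the limit of $(z(t+T_0)-z(t))/\mathsf w$. On the other hand, average \eqref{torque} over $[t,t+T_0]$, with $\ell=0$ and $\|f-p\|_{\rm f}=o(\vs)$. By the normalization of $\psi_E$ and $\chi_*$,
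\[
E=\lim\frac\nu{\mathsf w}\,\mathcal Z(\tilde t,\zeta(t)).
\]

Suppose now that $\nu/\mathsf w\to0$ along a sequence. Then the limit vanishes in all three cases. This contradicts \eqref{cac} on cylinders where $\sup_t\|w\|_{\rm v}$ is nearly attained. Hence $\mathsf w\le C\nu$, and case (iii) gives the second part of \eqref{conc}.
\end{proof}

\section{Positive entropy}\label{s6}

We can now state the main result.

\begin{theorem}\label{main}
Let $N=3$. Equation \eqref{eq} has a compact invariant set $\mathcal X$, on which it defines a flow, and a compact set $\mathcal X_0\subset\mathcal X$ such that the following assertions hold.
\begin{enumerate}
\item[(a)] Every orbit in $\mathcal X$ meets $\mathcal X_0$, and the return time is a continuous positive function.
\item[(b)] There is a continuous map of $\mathcal X_0$ onto $\{0,1\}^\Z$ which carries the return map to the shift.
\end{enumerate}
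In particular $\mathcal X$ has positive topological entropy and contains no equilibrium.
\end{theorem}

\begin{corollary}
Equation \eqref{eq} has a compact invariant set of positive entropy if and only if $N\ge3$.
\end{corollary}

\begin{proof}
For $N>3$, extend the functions in $\mathcal X$ trivially in the other variables. For $N\le2$, the theorem of \cite{GS1,GS2} recalled in the introduction and the ergodic theorem show that every invariant measure is carried by equilibria. The variational principle then gives zero entropy.
\end{proof}

To prove the theorem we first choose the function $\cH$, and then solve a sequence of periodic problems.

\begin{lemma}\label{horse}
There are a function $\cH$ as in Proposition \ref{med}, disjoint compact sets $Q_0,Q_1\subset\R^4$, and $c_2>0$ with the following property. For each $\mathbf b\in\{0,1\}^\Z$ there are coordinates $(s,\hat q)$, affine in $q$ and uniformly bounded in $C^2$ together with their inverses, in which the tube
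\[
\cO_{\mathbf b}=\{|\hat q_1|\le1,\ |\hat q'|\le1\},\qquad\hat q=(\hat q_1,\hat q')\in\R\times\R^3,
\]
lies in the interior of $\cO$ and satisfies the following conditions.
\begin{enumerate}
\item[(a)] On $\cO_{\mathbf b}$, $q\in Q_{b_k}$ whenever $|s-2\pi k|<c_2$.
\item[(b)] The field $\nabla\cH$ has $s$-component in $[\frac34,\frac54]$. It points outward on $|\hat q_1|=1$ and inward on $|\hat q'|=1$, with a uniform margin.
\end{enumerate}
\end{lemma}

\begin{proof}
Compositions of gradient flows of $\R^4$ include all positive definite matrices, and hence all of $GL^+(4)$. By conjugation they include the flows of the fields $S\nabla H$ with $S$ positive definite. Every vector field on a ball is a finite sum of such fields, because this is true of $\mathbf e_k\partial_kH$. By the Trotter formula, compositions of gradient flows approximate in $C^1_{\rm loc}$ the time-one map of any compactly supported time-dependent field.

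Take such a map with a Smale horseshoe having one unstable direction. Hyperbolic sets persist under $C^1$ perturbations \cite{KH}. So there is a smooth $H(s,q)$, $2\pi$-periodic in $s$, for which the period map of $dq/ds=-\nabla_qH$ has a horseshoe. Lyapunov coordinates along the orbit with itinerary $\mathbf b$ give a thin tube with the required properties for this equation. Finally set $\cH=s-\vartheta^2H(s,q/\vartheta)$. In the variables $(s,q/\vartheta)$ its gradient is $(1,-\nabla_qH)+O(\vartheta)$. It suffices to fix $\vartheta$ small.
\end{proof}

We fix this $\cH$. Given $\mathbf b$, let $\mathcal Z_0$ be the field
\[
\dot s=-\tanh s,\qquad \dot{\hat q}_1=\hat q_1,\qquad \dot{\hat q}'=-\hat q' .
\]
Given $T'\ge1$, let $\chi(\tilde t)$ have period $10(T'+2)$. Within a period it equals $1$ on $[0,T']$ and vanishes outside $[-1,T'+1]$. The fields
\[
\mathcal Z_\lambda=\lambda\chi\nabla\cH+(1-\lambda\chi)\mathcal Z_0,\qquad0\le\lambda\le1,
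\]
are bounded in $C^1$ uniformly in $\mathbf b$, $T'$ and $\lambda$. So one choice of $r_0$ and $R_0$ serves for all of them.

\begin{lemma}\label{per}
Equation \eqref{ctl} with $\mathcal Z=\mathcal Z_1$ has a periodic solution which satisfies the hypotheses of Lemma \ref{dyn}, with $\zeta(t)\in\cO_{\mathbf b}$ for all $t$ and $-1<s(0)<4$.
\end{lemma}

\begin{proof}
Let $T$ be the period of $\chi$ in the time $t$. The unknowns are a continuous $T$-periodic velocity $w$ of mean zero, forces $h$, and a point $\zeta_0$. For $\theta\in[0,1]$ put
\[
\xi(t)=\Xi(h,\zeta_0)+\theta\int_0^tw,\qquad\mathsf F(t)=F(\xi(t))+G(t),
\]
and let $\bar{\mathsf F}$ be the time average of $\mathsf F$. We work in the bounded open set $\mathcal U$ defined by the following conditions:
\begin{itemize}
\item $\sup_t\|w\|_{\rm v}<M\vs$ and $\|h\|_{\rm f}<M^2\vs$;
\item $\xi(t)$ satisfies \eqref{tube} with strict bounds on both norms;
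\item the path $\zeta(t)$ starting at $\zeta_0$ is periodic and stays in the interior of $\cO_{\mathbf b}\cap\{-1\le s\le2T'+8\}$.
\end{itemize}
Writing $\mathsf E$ for the last term of \eqref{mom}, we consider the system
\begin{equation}\label{LS}
w=\mathsf F-\bar{\mathsf F},\qquad h=\mathsf M(\xi(0))\big(\mathsf F(0)-\bar{\mathsf F}-G(0)\big)-\mathsf E(\xi(0)),\qquad\ell(h,\zeta_0)=0 .
\end{equation}
The right sides are coordinatewise continuous, and the first is Lipschitz in $t$. They decay at infinity faster than the norms require, because $DF=O(\kappa)$, $G$ has compact support, and $\mathsf E$ obeys \eqref{S}. So they define a compact map, and the Leray--Schauder degree applies.

At a solution we have $f(\xi(0))=h$. Comparing with \eqref{mom} gives $\mathsf M\bar{\mathsf F}=0$, so $\bar{\mathsf F}=0$. For $\theta>0$ it follows that $\xi(t/\theta)$ solves \eqref{ctl}, provided $\theta=1$ or $\lambda=0$. We first decrease $\lambda$ from $1$ to $0$, with $\theta=1$, and then decrease $\theta$ to $0$.

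For $\theta>0$ no solution lies on $\partial\mathcal U$. Lemmas \ref{stat} and \ref{dyn} make all the norm inequalities strict. Suppose that $\zeta(t)$ lies on a lateral face of the tube or on the face $s=-1$. There $\mathcal Z_\lambda$ is uniformly transversal. By \eqref{conc}, one of $\zeta(t\pm T_0)$ would lie outside, which is impossible. Also by \eqref{conc}, the function $s$ gains at most $2(T'+2)$ while $\chi\ne0$. During the rest of the period it decreases at slow rate at least $\frac12$ as long as $s\ge1$. Periodicity gives $s<2T'+8$ and $s(0)<4$.

For $\lambda=\theta=0$ the first equation reads $w=0$. Deform $\mathsf M$ to $\mu I$ and $\mathsf E$ to $0$, which turns the second equation into $h=-\mu G$. Throughout this deformation, \eqref{torque} gives $\ell=\nu(\mathcal Z_0(\zeta_0)+o(1))$. The degree is therefore, up to sign, the Brouwer degree of $\mathcal Z_0$ on the truncated tube. This is $\pm1$, since $\mathcal Z_0$ has a single nondegenerate zero there. Hence \eqref{LS} has a solution for $\lambda=\theta=1$.
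\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
The symmetric admissible configurations form a compact set in the product topology, since the central spike is at $0$. On this set $F$ is continuous, and it is Lipschitz for weighted supremum norms. Let $\mathcal Y$ be the set of configurations whose orbit under $\dot\xi=F(\xi)$ is entire and admissible and has the following properties. First, $Z(y(t))=z(\zeta(t))$ for a continuous path $\zeta(t)\in\cO$. Second,
\[
\nu/2\le s(t+T_0)-s(t)\le2\nu,\qquad|\dot\zeta|\le C\nu/T_0 .
\]
Third, $q(t)\in Q_0\cup Q_1$ whenever $\operatorname{dist}(s(t),2\pi\Z)<c_2$. Then $\mathcal Y$ is compact and carries a continuous flow.

The averaged phase $\bar s=T_0^{-1}\int_0^{T_0}s(t)\,dt$ is a continuous function from $\mathcal Y$ to $\R/2\pi\Z$. Along orbits its derivative lies in $[\nu/(2T_0),2\nu/T_0]$. So $\mathcal Y_0=\{\bar s=0\}$ is a global cross-section, with continuous return time at most $4\pi T_0/\nu$. On $\mathcal Y_0$ we have $s=O(\nu)$ modulo $2\pi$. Hence $q$ lies in exactly one of $Q_0,Q_1$. Recording this index at successive returns gives a continuous map $\mathcal Y_0\to\{0,1\}^\Z$ which carries the return map to the shift.

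This map is onto. Given $\mathbf b$ and an integer $k\ge1$, apply Lemma \ref{per} to the shifted sequence $(b_{j-k})_j$, with $T'=10\pi k$. On the slow time interval $[0,T']$ we have $G=0$, so the solution obeys the true equation there. Move the origin of time to the moment when $\bar s=2\pi k$, and let $k\to\infty$. By \eqref{conc} both ends of the interval recede to infinity. A subsequence therefore converges to an orbit in $\mathcal Y$. By Lemma \ref{horse}(a), its itinerary is $\mathbf b$.

It remains to return to \eqref{eq}. Formula \eqref{ans} defines a continuous map from $\mathcal Y$ to $C_{\rm loc}(\R^3)$, with uniformly bounded values. It sends orbits to solutions by Proposition \ref{cm}. It is also injective. Indeed, $u$ determines the set of centers up to a small error, and their labels are recovered by following the bonds from the central spike. For two uniformly close configurations, the bounds on $\Phi_i$ give $\|u-u'\|_\infty\ge c\sup_i|\xi_i-\xi_i'|$.

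The images $\mathcal X$ and $\mathcal X_0$ of $\mathcal Y$ and $\mathcal Y_0$ thus satisfy (a) and (b). The entropy of $\mathcal X$ is at least $\nu\log2/(4\pi T_0)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMPW} W. Ao, M. Musso, F. Pacard and J. Wei, \emph{Solutions without any symmetry for semilinear elliptic problems}, J. Funct. Anal. 270 (2016).
\bibitem{CS} M. Camar-Eddine and P. Seppecher, \emph{Determination of the closure of the set of elasticity functionals}, Arch. Ration. Mech. Anal. 170 (2003).
\bibitem{ER} J.-P. Eckmann and J. Rougemont, \emph{Coarsening by Ginzburg--Landau dynamics}, Comm. Math. Phys. 199 (1998).
\bibitem{GS1} Th. Gallay and S. Slijep\v cevi\'c, \emph{Energy flow in formally gradient partial differential equations on unbounded domains}, J. Dynam. Differential Equations 13 (2001).
\bibitem{GS2} Th. Gallay and S. Slijep\v cevi\'c, \emph{Distribution of energy and convergence to equilibria in extended dissipative systems}, J. Dynam. Differential Equations 27 (2015).
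\bibitem{He} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge Univ. Press, 1995.
\bibitem{KMR} V. A. Kozlov, V. G. Maz'ya and J. Rossmann, \emph{Elliptic Boundary Value Problems in Domains with Point Singularities}, Amer. Math. Soc., 1997.
\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).
\bibitem{MP} V. G. Maz'ya and B. A. Plamenevskii, \emph{Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary}, Math. Nachr. 81 (1978).
\bibitem{Po} P. Pol\'a\v cik, \emph{Convergence and quasiconvergence properties of solutions of parabolic equations on the real line: an overview}, in Patterns of Dynamics, Springer, 2017.
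\bibitem{Sl} S. Slijep\v cevi\'c, \emph{Entropy of scalar reaction-diffusion equations}, Math. Bohem. 139 (2014).
\bibitem{SW} R. Srzednicki and K. W\'ojcik, \emph{A geometric method for detecting chaotic dynamics}, J. Differential Equations 135 (1997).
\bibitem{TZ} D. Turaev and S. Zelik, \emph{Analytical proof of space-time chaos in Ginzburg--Landau equations}, Discrete Contin. Dyn. Syst. 28 (2010).
\bibitem{Ze} S. Zelik, \emph{Formally gradient reaction-diffusion systems in $\R^n$ have zero spatio-temporal topological entropy}, Discrete Contin. Dyn. Syst., suppl. (2003).
\bibitem{ZM} S. Zelik and A. Mielke, \emph{Multi-pulse evolution and space-time chaos in dissipative systems}, Mem. Amer. Math. Soc. 198 (2009).
\end{thebibliography}
\end{document}
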